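\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{cond}[theo]{Condition}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\vx}{\vec{\mathsf x}}
\newcommand{\vy}{\vec{\mathsf y}}
\newcommand{\toP}{\stackrel{\PP}{\longrightarrow}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title{The Second Eigenvalue of Directed Random Graphs\\ with Given Degree Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the limit of the second largest eigenvalue modulus of the directed configuration model, allowing unbounded degrees of infinite variance. For independent in- and out-degrees with mean $\mu>1$ and regularly varying tails of indices $\alpha,\beta>1$, the limit for the adjacency matrix is $\mu^{\max\{1/2,\,1/\alpha+1/\beta-1\}}$. Thus the square-root law holds precisely when $1/\alpha+1/\beta\le 3/2$. For the transition matrix of the random walk we identify all the outlying eigenvalues and the limiting distribution of the spectral gap. The edge of its spectrum is a minimum of fractional moments, and can be strictly smaller than the second-moment value. To locate the edge we show that, for both matrices, the empirical eigenvalue distribution of the supercritical model converges as soon as the degrees have finite mean.
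\end{abstract}

\section{Introduction}

The speed of a linear process on a directed network is governed by the largest eigenvalues of a non-symmetric matrix. For instance, on a web graph without dangling pages, the power iteration for PageRank converges at a rate equal to the damping factor times the second eigenvalue modulus of the random walk. Chen and Olvera-Cravioto \cite{CO} showed how to generate directed random graphs whose in- and out-degree distributions $F$ and $G$ may be as heavy-tailed as those of the web. In this paper we determine the leading eigenvalues of the directed configuration model with such degrees.

Suppose that $F$ and $G$ have mean $\mu>1$ and regularly varying tails of indices $\alpha,\beta>1$. We prove that the two largest eigenvalues of the adjacency matrix $A$ satisfy
\begin{equation}\label{eq:main}
\lambda_1(A)\toP\mu,\qquad |\lambda_2(A)|\toP\mu^{\max\{1/2,\ 1/\alpha+1/\beta-1\}} .
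\end{equation}
The value $\sqrt\mu$, familiar from regular digraphs, therefore persists well into the range of infinite variance, and then fails. When $\alpha=\beta$ the transition is at $\alpha=4/3$. Beyond it, the hubs create a ring of order $\log n$ eigenvalues outside the rest of the spectrum.

The transition matrix $P$ behaves differently. If $\xi\sim G$ and $\xi\ge1$, then $|\lambda_2(P)|$ converges in distribution to the larger of
\begin{equation}\label{eq:rhointro}
\rho=\min_{0<\theta\le2}\big(E[\xi^{1-\theta}]\big)^{1/\theta}
\end{equation}
and an explicit random variable produced by the short cycles of the graph. The minimum need not be attained at $\theta=2$. We prove this in a form that allows dependent in- and out-degrees. For both matrices we also prove that the empirical distribution of all $n$ eigenvalues converges, and that $\sqrt\mu$, respectively $\rho$, is the radius of the support of the limit.

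For degrees between $2$ and a constant, Coste \cite{Coste} proved an upper bound on $|\lambda_2(P)|$: the larger of the value at $\theta=2$ and the reciprocal of the minimum out-degree. Upper bounds for the adjacency matrices of Erd\H{o}s--R\'enyi and regular digraphs were derived from the characteristic polynomial in \cite{Coste2,CLZ}. Very recently, Coste and Zhu \cite{CZ} treated the spectral edge of Erd\H{o}s--R\'enyi digraphs, and Bordenave and Zhu \cite{BZ} gave a second eigenvalue lower bound for the directed configuration model; neither work is used here. Convergence of the eigenvalue distribution at bounded mean degree was proved by Sah, Sahasrabudhe and Sawhney \cite{SSS} for Erd\H{o}s--R\'enyi digraphs. For regular digraphs it was conjectured in \cite{BC} and proved by He and Huang \cite{HH}. For general degrees, the cavity method predicts the limit and the edge of the adjacency spectrum \cite{MNR,NM}. We are not aware of an earlier appearance of the transition in \eqref{eq:main}, or of an exact limit for the spectral gap with heavy-tailed degrees.

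Our upper bounds follow the characteristic polynomial method of Bordenave, Chafa\"{\i} and Garc\'{\i}a-Zelada \cite{BCG}. The new input is a fractional moment inequality for sums of principal minors. It uses the exterior powers of the standard representation of the symmetric group, which also appear in \cite{HPS}. For the eigenvalue distribution we use Girko's Hermitization (see \cite{BC}), where the difficulty is to control small singular values. We map approximate null vectors to a torus and apply an entropy inequality of the kind used by Backhausz and Szegedy \cite{BS}; compare Huang's count over finite fields \cite{Huang}. We combine this with unique-neighbor expansion, as in \cite{SSS}, with transpositions, which are also used in \cite{HH}, and with decoupling, as in \cite{CTV}.

Section \ref{S.Bulk} introduces the model and describes the eigenvalue distribution. Section \ref{S.Largest} states the results on the largest eigenvalues, for the transition matrix in Subsection \ref{SS.P} and for the adjacency matrix in Subsection \ref{SS.A}. All proofs are in Section \ref{S.Proofs}.

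\section{The bulk of the spectrum}\label{S.Bulk}

For each $n$, node $i\in\{1,\dots,n\}$ has $N_i$ inbound and $D_i$ outbound stubs, where $L=\sum_iN_i=\sum_iD_i$. The \emph{directed configuration model} is the multigraph obtained by pairing outbound with inbound stubs uniformly at random. As in \cite{CO}, the \emph{erased} model deletes self-loops and merges parallel edges, and the \emph{repeated} model conditions the multigraph to be simple. Unless stated otherwise we mean the multigraph. We write w.h.p.\ for ``with probability tending to one'' and $\Rightarrow$ for convergence in distribution.

\begin{cond}\label{C}
There are nonnegative integer random variables $(\gamma,\xi)$ such that:
\begin{enumerate}
\item the empirical distribution of the pairs $(N_i,D_i)$ converges weakly to that of $(\gamma,\xi)$;
\item $L/n\to E[\gamma]=E[\xi]=\mu\in(0,\infty)$;
\item $n^{-1}\sum_iN_iD_i\to E[\gamma\xi]<\infty$.
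\end{enumerate}
\end{cond}

Throughout the paper we assume that the graph is supercritical, that is,
\[ \nu:=E[\gamma\xi]/\mu\in(1,\infty]. \]

\begin{rem}\label{R.CO}
By passing to subsequences, our results extend to random degrees for which the hypotheses hold in probability. The main example is the algorithm of \cite[Section 2.1]{CO}. It takes distributions $F,G$ with mean $\mu$ whose tails are at most $x^{-\alpha}$ and $x^{-\beta}$ times slowly varying functions, where $\alpha,\beta>1$. It draws independent i.i.d.\ samples $\{\gamma_i\}$ and $\{\xi_i\}$, conditions on an event of probability $1-o(1)$, and returns degrees with $N_i-\gamma_i,\,D_i-\xi_i\in\{0,1\}$. By \cite[Proposition 2.11]{CO}, Condition \ref{C} then holds in probability with $\gamma\sim F$ and $\xi\sim G$ independent, so that $\nu=\mu$.
\end{rem}

\begin{defn}
Let $A_{ij}$ be the number of edges from $i$ to $j$, and let $P_{ij}=A_{ij}/\max\{D_i,1\}$. We write $M=\mathrm{diag}(w_i)A$ for either matrix, with $w_i=1$ or $w_i=1/\max\{D_i,1\}$, and correspondingly $w=1$ or $w=1/\max\{\xi,1\}$. In the erased model the edges and out-degrees are those of the erased graph. The eigenvalues are ordered so that $|\lambda_1|\ge\dots\ge|\lambda_n|$, and $\Lambda_n=n^{-1}\sum_j\delta_{\lambda_j}$. Finally,
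\[ \varphi(\theta)=\frac{E[\gamma\xi w^\theta]}{\mu},\qquad \rho=\inf_{0<\theta\le2}\varphi(\theta)^{1/\theta}. \]
\end{defn}

For $M=A$ we have $\rho=\sqrt\nu$. For $M=P$, with independent degrees and $\xi\ge 1$, we recover \eqref{eq:rhointro}.

\begin{theo}\label{T.Bulk}
Assume Condition \ref{C}(a)--(b), and let $M=A$ or $M=P$. In both the configuration model and the erased model, $\Lambda_n$ converges weakly in probability to the same deterministic, rotation invariant probability measure $\Lambda$. Moreover,
\[ \sup\{|\lambda|:\lambda\in\operatorname{supp}\Lambda\}=\rho . \]
\end{theo}

To describe $\Lambda$, let $s^+$ and $s^-$ be the largest solutions in $[0,1]$ of
\[ \mu(1-s^+)=E[\gamma(1-s^+)^\xi],\qquad \mu(1-s^-)=E[\xi(1-s^-)^\gamma]. \]
Consider $(\mathrm{Bin}(\gamma,s^-),\mathrm{Bin}(\xi,s^+),w)$, where the binomials are independent given $(\gamma,\xi)$. Let $c_0$ be the probability that both are positive, and let $(\gamma',\xi',w')$ have the law of the triple conditioned on this event. For $r,\eta>0$ consider the following equations for the laws of two nonnegative random variables $a$ and $b$:
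\begin{equation}\label{eq:RDE}
a\stackrel d=\frac{S^+_{\xi'}}{r^2+S^+_{\xi'}S^-_{\gamma'-1}},\qquad
b\stackrel d=\frac{w'^2S^-_{\gamma'}}{r^2+S^+_{\xi'-1}S^-_{\gamma'}} .
\end{equation}
Here $S_j^+=\eta+w'^2(a_1+\dots+a_j)$ and $S_j^-=\eta+b_1+\dots+b_j$, where the $a_i$ and $b_i$ are copies of $a$ and $b$, independent of each other and of the triple. The law of the triple is size-biased by $\gamma'$ in the first equation and by $\xi'$ in the second.

\begin{prop}\label{P.Formula}
The equations \eqref{eq:RDE} have a unique solution. With $S^+=S^+_{\xi'}$ and $S^-=S^-_{\gamma'}$ under the unbiased law, for every $r>0$ with $\Lambda(|\lambda|=r)=0$,
\[ \Lambda(|\lambda|>r)=c_0\lim_{\eta\downarrow0}E\left[\frac{S^+S^-}{r^2+S^+S^-}\right]. \]
\end{prop}

For $M=A$ and $\gamma=\xi=d$ this gives $\Lambda(|\lambda|\le r)=(d-1)r^2/(d^2-r^2)$ for $r\le\sqrt d$, which is the oriented Kesten--McKay law of \cite{HH}.

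\section{The largest eigenvalues}\label{S.Largest}

By Theorem \ref{T.Bulk}, a positive fraction of the eigenvalues lies outside any centered disc of radius less than $\rho$. We now describe the eigenvalues of modulus greater than $\rho$.

\subsection{The transition matrix}\label{SS.P}

Assume Condition \ref{C}, and define $\xi^*$ by $\PP(\xi^*=j)=E[\gamma\xi 1(\xi=j)]/E[\gamma\xi]$. Independently for each $\ell\ge1$, take a Poisson$(\nu^\ell/\ell)$ number of \emph{cycles} of length $\ell$. Give each cycle an independent weight $W$, distributed as a product of $\ell$ independent copies of $1/\xi^*$. Let $\Xi$ be the multiset consisting of the $\ell$ roots of $\lambda^\ell=W$ for each cycle, together with the point $\varphi(1)$ if $\rho<\inf_{0<\theta\le1}\varphi(\theta)^{1/\theta}$.

\begin{theo}\label{T.P}
Assume Condition \ref{C} and let $M=P$. For each $r>\rho$, the multiset $\Xi$ almost surely has finitely many points in $\{|\lambda|>r\}$. As a point process on $\{|\lambda|>\rho\}$, the spectrum of $P$ converges in distribution to the restriction of $\Xi$. For each fixed $j$, $|\lambda_j(P)|$ converges in distribution to the $j$th largest modulus in this restriction, taken to be $\rho$ if there are fewer than $j$ points. In particular, if $\xi\ge1$ a.s., then $|\lambda_1(P)|\toP1$ and
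\[ |\lambda_2(P)|\Rightarrow\max\Big\{\rho,\ \sup_{\rm cycles}W^{1/\ell}\Big\}. \]
\end{theo}

\begin{rem}
The minimum over $\theta$ matters even for bounded degrees. Let $\gamma,\xi$ be independent, equal to $2$ with probability $0.05$ and to $10^4$ otherwise. Then $\varphi(2)^{1/2}>0.158$, whereas $\rho\le\varphi(3/2)^{2/3}<0.127$. Hence $|\lambda_2(P)|<0.13$ with probability bounded away from zero, and $\varphi(2)^{1/2}$ is not a lower bound for $|\lambda_2(P)|$. The second moment is dominated by paths too rare to occur, as in the frozen phase of directed polymers with complex weights \cite{DES}.
\end{rem}

\subsection{The adjacency matrix}\label{SS.A}

For $A$, short cycles create no outliers, but hubs can. Their influence is measured by
\begin{equation}\label{eq:Q}
Q_n(\theta)=L^{-1-\theta}\Big(\sum_iN_i(w_iD_i)^\theta\Big)\Big(\sum_iD_i(w_iN_i)^\theta\Big),
\end{equation}
where $w_i=1$ in this subsection.

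\begin{theo}\label{T.A}
Assume Condition \ref{C}, and suppose that $Q_n(\theta)$ is bounded for some $\theta\in(1,2]$. Then $\lambda_1(A)\toP\nu$, and for all fixed $j\ge2$ and $\epsilon>0$, w.h.p.
\[ \sqrt\nu-\epsilon\le|\lambda_j(A)|\le\nu^{1/\theta}+\epsilon . \]
\end{theo}

For power laws the best upper bound of this form is exact.

\begin{theo}\label{T.Power}
Let the degrees be generated as in Remark \ref{R.CO}, where $\mu>1$ and the tails of $F$ and $G$ are regularly varying with indices $\alpha,\beta>1$. Put $\sigma=1/\alpha+1/\beta-1$. Then $\lambda_1(A)\toP\mu$ and, for every fixed $j\ge2$,
\[ |\lambda_j(A)|\toP\mu^{\max\{1/2,\sigma\}} . \]
If $\sqrt\mu<r<\mu^\sigma$, the number of eigenvalues of modulus greater than $r$ lies w.h.p.\ between two positive multiples of $\log n$.
\end{theo}

The exponent has a simple explanation. About $n^\sigma$ edges lead from a node of near-maximal out-degree to a node of near-maximal in-degree, while the way back takes about $\log_\mu n$ steps. On its own, a cycle of this length and multiplicity has eigenvalues of modulus $\mu^\sigma$.

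\begin{rem}
(i) If the second moments of the degrees also converge to those of $(\gamma,\xi)$ and are finite, then $Q_n(2)\to0$, and the multigraph is simple with probability bounded away from zero \cite[Theorem 3.6]{CO}. Hence Theorem \ref{T.Bulk} and the limit $|\lambda_2(A)|\toP\sqrt\nu$ hold for the repeated model, that is, for uniform simple digraphs. (ii) For the erased model we prove only Theorem \ref{T.Bulk} and the lower bound on $|\lambda_2|$ that it implies.
\end{rem}

\section{Proofs}\label{S.Proofs}

The two subsections below correspond to Sections \ref{S.Bulk} and \ref{S.Largest}. The second uses only the statement of Theorem \ref{T.Bulk} and can be read first. Constants $C$ do not depend on $n$. We often use the following consequence of Condition \ref{C}(a)--(b): any $o(n)$ nodes carry $o(n)$ stubs.

\subsection{The bulk of the spectrum}

The \emph{core} is what remains of the multigraph after repeatedly deleting nodes of out-degree zero, and then nodes of in-degree zero. We analyze it in the manner of \cite{JL}.

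\begin{lemma}\label{L.Core}
Given the deleted edges, the core is a directed configuration model. It has $(c_0+o_\PP(1))n$ nodes, where $c_0>0$. Its degrees, together with the original weights $w_i$, satisfy Condition \ref{C}(a)--(b) in probability with limit $(\gamma',\xi',w')$. This limit has the same function $\varphi$.
\end{lemma}

\begin{proof}
Give the outbound stubs independent uniform labels in $[0,1]$. Call a node dead if it has no unpaired outbound stub. While some dead node has an unpaired inbound stub, pair that stub with the unpaired outbound stub of smallest label. When the process stops, the remaining pairing is uniform.

Let $g(u)=E[\gamma u^\xi]/\mu$. Uniformly in $u$, there are $L(u+o_\PP(1))$ labels below $u$, and the nodes with no label above $u$ have $L(g(u)+o_\PP(1))$ inbound stubs. Since $g$ is convex and $g'(1)=\nu>1$, we have $s^+>0$, $g(u)>u$ for $u<1-s^+$, and $g(u)<u$ for $1-s^+<u<1$. So the process stops at $u=1-s^++o_\PP(1)$. The survivors keep their in-degrees, and their limiting out-degree is $\mathrm{Bin}(\xi,s^+)$, restricted to be positive.

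Repeat with the directions reversed. The generating function is now $E[s^+\xi u^\gamma]/(s^+\mu)$, so in-degrees are thinned with probability $s^-$. The two thinnings multiply both $E[\gamma\xi w^\theta]$ and the number of edges by $s^+s^-$, so $\varphi$ is unchanged.
\end{proof}

Deleted nodes lie on no cycle and contribute only zero eigenvalues. \emph{For the rest of this subsection we replace the graph by its core}, and reuse the symbols $n,L,N_i,D_i,\mu$. Thus all degrees are positive, and $M=\Omega^{-1}A$, where $\Omega=\mathrm{diag}(\omega_i)$ has positive integer entries with sum $O(n)$. Node $i$ has \emph{type} $(N_i,D_i,\omega_i)$. A type $\tau=(d^-,d^+,\omega)$ has limiting frequency $p_\tau$, and in limiting statements we only consider types with $p_\tau>0$. Since $\nu>1$, some type $\tau_0$ has $d^+\ge2$, and some type has $d^-\ge2$.

Let $\mathcal Z$ be the set of $z\in\mathbb Q(i)$ lying on neither the axes nor the diagonals. It is dense in $\C$. No positive power of $z\in\mathcal Z$ is real, because the only roots of unity in $\mathbb Q(i)$ are $\pm1,\pm i$. Fix $z\in\mathcal Z$ and a positive integer $q$ with $qz\in\mathbb Z[i]$, and put
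\[ X=A-z\Omega . \]
In the erased model $X$ is formed from the erased edges and weights, but all graph notions, including types, still refer to the multigraph. In both models $\sum_{i,j}|X_{ij}|=O(n)$. An edge between nodes of bounded degree is a self-loop or a parallel edge with probability $O(1/n)$, so there are $o_\PP(n)$ self-loops and parallel edges. Hence w.h.p.
\begin{equation}\label{eq:erased}
\text{the two versions of $X$ differ in $o(n)$ rows and columns.}
\end{equation}

We identify an edge $e$ with its outbound stub, and write $t(e)$ and $h(e)$ for its tail and head. Let $E_0$ be the set of outbound stubs at nodes of type $\tau_0$. It contains a positive fraction of all edges.

Our first aim is to show that approximate null vectors of $X$ cannot be nearly constant on a large set. Given a coloring of the edges, the \emph{pattern} of a node lists the colors on its stubs. Let $H$ denote entropy and let $n_\tau$ be the number of nodes of type $\tau$.

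\begin{lemma}\label{L.Entropy}
There are $\epsilon_n\to0$ such that w.h.p.\ every edge coloring with at most $1/\epsilon_n$ colors satisfies
\[ \sum_\tau n_\tau H(\text{pattern of a uniform node of type }\tau)\ge L\,H(\text{color of a uniform edge})-\epsilon_nn . \]
\end{lemma}

\begin{proof}
Fix the number $K$ of colors, $\epsilon>0$, and a finite set of types outside which there are at most $\epsilon n$ stubs. There are polynomially many choices of empirical pattern laws $\mathcal Q_\tau$ for these types and of an empirical color law $\pi$. For each choice, at most $K^{\epsilon n}\exp(\sum n_\tau H(\mathcal Q_\tau))$ colorings of the stubs have these statistics. The pairing respects such a coloring with probability $\prod_c(L\pi_c)!/L!\le(L+1)^Ke^{-LH(\pi)}$. A union bound gives the inequality with error $\epsilon(1+\log K)n$. Now let $\epsilon\to0$ and $K\to\infty$ slowly.
\end{proof}

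A sequence of vectors $x\in\C^n$ is \emph{almost null} for $X$ if $|(Xx)_i|\le1$ for all but $o(n)$ indices. It is \emph{diffuse} if, for each fixed $R$, the fraction of edges with $|x_{h(e)}-c|\le R$ tends to zero uniformly in $c\in\C$.

\begin{lemma}\label{L.Torus}
Fix a sequence of graphs satisfying \eqref{eq:erased} and the conclusion of Lemma \ref{L.Entropy}. Let $x$ be almost null for $X$.
\begin{enumerate}
\item If $|x_{h(e)}|\ge R_n$ on a fixed positive fraction of the edges, where $R_n\to\infty$, then $x$ is diffuse.
\item If $x$ is diffuse and $y$ is almost null for $X^T$, then the fraction of $e\in E_0$ with $|x_{h(e)}+y_{t(e)}-c|\le2$ tends to zero uniformly in $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: limits on the torus.} In case (a) take $y=0$. Given complex numbers $\zeta_n\to0$, reduce $\zeta_nx$ and $\zeta_ny$ modulo $\mathbb Z[i]$, obtaining values in $\T=\C/\mathbb Z[i]$. At a uniform node of type $\tau$, record its two values $\sx,\sy$, the $x$-values $\vx=(\sx_1,\dots,\sx_{d^+})$ of its out-neighbors, and the $y$-values $\vy=(\sy_1,\dots,\sy_{d^-})$ of its in-neighbors. Along a subsequence these laws converge for all $\tau$. In any such limit,
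\begin{equation}\label{eq:rel}
(qz\omega)\,\sx=q\sum_j\sx_j,\qquad(qz\omega)\,\sy=q\sum_j\sy_j .
\end{equation}
Let $\Gamma$ be the limiting law of the pair ($x$-value of the head, $y$-value of the tail) of a uniform edge, and let $\pi$ be its first marginal. Counting edges from either end gives
\begin{equation}\label{eq:mass}
\mu\Gamma=\sum_\tau p_\tau\sum_{j\le d^+}\mathrm{Law}_\tau(\sx_j,\sy)=\sum_\tau p_\tau\sum_{j\le d^-}\mathrm{Law}_\tau(\sx,\sy_j).
\end{equation}
Any finite Borel partition of $\T^2$ defines an edge coloring, and
\begin{equation}\label{eq:ent}
\sum_\tau p_\tau H_\tau(\text{pattern})\ge\mu H(\text{color under }\Gamma).
\end{equation}
For partitions with $\Gamma$-null boundaries this follows from Lemma \ref{L.Entropy}. The general case follows by approximation in measure with a fixed number $K$ of colors, since $H_\tau(\text{pattern})\le(d^-+d^+)\log K$.

Let $[\,\cdot\,]$ denote the cell in a finite partition of $\T$, and color each edge by the cell of the $x$-value of its head. By \eqref{eq:mass} and \eqref{eq:ent}, the relative entropies satisfy
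\begin{equation}\label{eq:KL}
\sum_\tau p_\tau\,\mathrm{KL}\big(\mathrm{Law}_\tau[\vx]\,\big\|\,[\pi]^{\otimes d^+}\big)
=\mu H([\pi])-\sum_\tau p_\tau H_\tau([\vx])\le\sum_\tau p_\tau H_\tau([\sx]\mid[\vx]).
\end{equation}
Take the grid of $4^J$ squares. In either relation of \eqref{eq:rel}, the squares of all variables but one leave at most $e^{c_\tau}$ possible squares for the last one, where $c_\tau=C\log(d^-+d^++\omega)$. Since $\sum p_\tau c_\tau<\infty$, the right side of \eqref{eq:KL} is bounded in $J$. Letting $J\to\infty$ shows that
\begin{equation}\label{eq:ac}
\mathrm{Law}_\tau(\vx)\ \text{is absolutely continuous with respect to}\ \pi^{\otimes d^+}.
\end{equation}

\emph{Step 2: atoms.} Let $\mathcal A$ be the set of atoms of $\pi$. We claim that if $\mathcal A\ne\emptyset$, and no two distinct points of $\mathcal A\cup\{0\}$ differ by a torsion element, then $\pi=\delta_0$.

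If all $\sx_j$ lie in $\mathcal A$, then $\sx$ lies in a fixed countable set, and so a.s.\ in $\mathcal A$, by \eqref{eq:mass}. If some $\sx_j\notin\mathcal A$, then a.s.\ $\sx\notin\mathcal A$, by \eqref{eq:rel} and \eqref{eq:ac}. The right side of \eqref{eq:KL} therefore vanishes for the partition $\{\mathcal A,\mathcal A^c\}$. So for each type the events $\{\sx_j\in\mathcal A\}$ are independent with probability $\pi(\mathcal A)$. Now \eqref{eq:mass} gives $\mu\pi(\mathcal A)=\sum_\tau p_\tau d^-\pi(\mathcal A)^{d^+}$, and the presence of $\tau_0$ forces $\pi(\mathcal A)=1$.

By \eqref{eq:rel}, $\vx$ determines $\sx$ up to torsion, and hence exactly. These variables are discrete, so $[\sx]$ can be guessed from $[\vx]$ with probability tending to one as $J\to\infty$. There are always at most $e^{c_\tau}$ candidates. By Fano's inequality and dominated convergence, the right side of \eqref{eq:KL} tends to zero. Thus the $\sx_j$ are i.i.d.\ with law $\pi$, for each type.

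Embed $\mathcal A$ in $\T$ modulo torsion. This is a vector space over $\mathbb Q(i)$, in which $z\omega\sx=\sum_j\sx_j$. Let $a$ be an atom of maximal mass. For every type $\PP_\tau(\sx=a)\le\pi(\{a\})$, and \eqref{eq:mass} forces equality. For $\tau_0$, equality means that $z\omega a-a_2-\dots-a_{d^+}$ is an atom of maximal mass for all $a_2,\dots,a_{d^+}\in\mathcal A$. Hence $\mathcal A$ is finite. Its $d^+$-fold sumset lies in $z\omega\mathcal A$, while in a torsion-free group it has at least $2|\mathcal A|-1$ elements. So $\mathcal A=\{a\}$ and $(d^+-z\omega)a=0$. As $z$ is not real, $a$ is a torsion element of $\T$, so $a=0$. This proves the claim.

\emph{Step 3: proof of (a).} Suppose that along a subsequence a disc of fixed radius contains a fixed fraction of the values $x_{h(e)}$. Take $\zeta_n=R_n^{-1/2}V$, with $V$ uniform on the unit square. Along a further subsequence the random family of empirical laws converges in distribution. Every point in the support of the limit is a limit of the kind in Step 1, for suitable deterministic values of $V$. The random limit $\pi$ has an atom almost surely.

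The density of $Vv$ modulo $\mathbb Z[i]$ is bounded uniformly over $|v|\ge\delta$, for each $\delta>0$. Hence for $u\in\T\setminus\{0\}$, the probability that $Vv$ is within $\epsilon$ of $u$ tends to zero with $\epsilon$, uniformly in $v\in\C$. It follows that a.s.\ no nonzero torsion element is an atom of $\pi$ or a difference of two atoms. By Step 2, $\pi=\delta_0$ a.s. But on a fixed positive fraction of the edges $\zeta_nx_{h(e)}$ has bounded density, so $E[\pi(\{0\})]<1$, a contradiction.

\emph{Step 4: proof of (b).} Choose $\delta_n\to0$ so slowly that $\delta_n|x_{h(e)}-x_{h(f)}|\to\infty$ in probability, for independent uniform edges $e,f$. Each nontrivial Fourier coefficient of the empirical law of $\delta_nVx_{h(e)}$ then tends to zero in mean square. So we can choose $\zeta_n\to0$ for which $\pi$ is the uniform law. If (b) fails, some such limit has $\PP_{\tau_0}(\sx_j+\sy=c)=\delta>0$ for some $c\in\T$ and some $j$, say $j=1$.

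Use the grid, omit the brackets, and put $H_0=\log4^J$. Color each edge by both of its squares. By \eqref{eq:mass}, and since conditioning reduces entropy,
\[ \mu H(\Gamma)\ge\mu H_0+\sum_\tau p_\tau\sum_jH_\tau(\sy_j\mid\sx)\ge\mu H_0+\sum_\tau p_\tau H_\tau(\vy\mid\sx). \]
On the other hand, $H_\tau(\text{pattern})\le d^+H_0+H_\tau(\vy\mid\sx,\vx)+2c_\tau$. So \eqref{eq:ent} bounds the conditional mutual information:
\[ \sum_\tau p_\tau I_\tau(\vx;\vy\mid\sx)\le2\sum_\tau p_\tau c_\tau . \]
Now fix the type $\tau_0$, and let $O(1)$ mean bounded in $J$. By \eqref{eq:KL}, $H(\vx)\ge d^+H_0-O(1)$. Since $\sx_2$ is determined, up to $e^{c_{\tau_0}}$ choices, by $\sx$ and the other $\sx_j$, we also have $H(\vx)\le H(\sx_1\mid\sx)+(d^+-1)H_0+O(1)$. Therefore
\[ H(\sx_1\mid\sy)\ge H(\sx_1\mid\sx,\vy)-O(1)\ge H(\sx_1\mid\sx)-O(1)\ge H_0-O(1). \]
But the event $\{\sx_1+\sy=c\}$ gives $H(\sx_1\mid\sy)\le(1-\delta)H_0+O(1)$, which is a contradiction for large $J$.
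\end{proof}

To apply part (a) we must pass from a few large coordinates to many. The \emph{volume} of a set $S$ of nodes is $\sum_{i\in S}N_i$. A node $i$ is a \emph{witness} for $S$ if either $i\in S$ and $i$ sends no edge to $S$, or $i\notin S$ and $i$ sends exactly one edge to $S$. Row $i$ of $X$ then has exactly one nonzero entry in the columns $S$, of modulus at least $\min\{1,|z|\}$.

\begin{lemma}\label{L.Witness}
There is $c>0$ such that the following holds w.h.p., uniformly in the choice of a deterministic set $U$ of at most two nodes. Every nonempty $S$ of volume $s\le cn$ either has more than $cs/\log(n/s)$ witnesses outside $U$, or has at most $\log n$ nodes, avoids $U$, and induces a disjoint union of cycles.
\end{lemma}

\begin{proof}
Fix $s$ and put $r=\lfloor cs/\log(n/s)\rfloor$. We bound the expected number of sets $S$ of volume $s$ that have at most $r$ witnesses outside $U$, and in which exactly $j$ nodes send an edge to $S$.

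The other nodes of $S$ are witnesses, so they can be chosen in at most $4\sum_{i\le r}\binom ni\le4e^{3cs}$ ways. We specify each of the $j$ nodes by an outbound stub paired into $S$. There are at most $\binom Lj$ sets of $j$ stubs, and a given one is paired into $S$ with probability $\binom sj/\binom Lj$.

Pair the remaining $s-j$ inbound stubs of $S$ in turn. Call a step wasted if the tail it finds belongs to $S\cup U$ or has been found before. This has conditional probability at most $\kappa$, where $\kappa L/2$ is the largest total out-degree of $2s+2$ nodes. For large $n$, we can make $\kappa$ arbitrarily small by decreasing $c$. The number of witnesses outside $U$ is at least $s-j$ minus twice the number of wasted steps. So at least $(s-j-r)/2$ steps are wasted.

Fix a small $\delta>0$. If $j\le(1-\delta)s$ and $c$ is small in terms of $\delta$, the expected number is at most $4e^{3cs}4^s\kappa^{\delta s/4}\le4e^{-s}$. If $j>(1-\delta)s$, then at least $2j-s$ of the $j$ nodes have in-degree one. Nodes of in-degree one carry at most a fraction $b<1$ of the outbound stubs. The expected number is then at most
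\[ 4e^{3cs}\binom sj\binom j{s-j}b^{(1-2\delta)s}, \]
which decays exponentially in $s$ if $\delta$ and $c$ are small. Thus the total contribution of $s>K$ tends to zero as $K\to\infty$, uniformly in large $n$.

For $s\le K$ and large $n$ we have $r=0$ and $\kappa=o(1)$, so the case $j<s$ contributes $o(1)$. If $j=s$, then $S$ induces disjoint cycles of nodes of in-degree one. Following inbound stubs backwards shows that a node of $U$ lies on such a cycle of length at most $K$ with probability $O(K\max_iD_i/L)=o(1)$.
\end{proof}

Put $B_k=\exp(\log^4(n/k))$.

\begin{lemma}\label{L.Spread}
Let $U$ be as in Lemma \ref{L.Witness}, and let $\sqrt n\le k=o(n)$. There are $\delta_n\to0$ such that the following holds w.h.p., uniformly in $U$. Suppose $x$ satisfies one of the conditions
\begin{itemize}
\item[(A)] $\|x\|_\infty\ge B_1$, and $|(Xx)_i|\le1$ for all $i\notin U$;
\item[(B)] $|x_i|\ge B_k$ for at least $k/4$ indices, and $\|Xx\|_2^2\le k$.
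\end{itemize}
Then for every $c\in\C$ and every $y$ such that $X^Ty$ has at most two nonzero entries, at most a fraction $\delta_n$ of the $e\in E_0$ satisfy $|x_{h(e)}+y_{t(e)}-c|\le2$. For $y=0$, the same holds with $X^T$ in place of $X$ and $t(e)$ in place of $h(e)$.
\end{lemma}

\begin{proof}
Take any sequence of graphs satisfying \eqref{eq:erased} and the conclusions of Lemmas \ref{L.Entropy} and \ref{L.Witness}, and any sequence of such vectors $x$. They are almost null. In case (A) set $k=1$. By Lemma \ref{L.Torus} it suffices to show that $\{i:|x_i|\ge n/k\}$ has volume at least $c_1n$, for a fixed $c_1>0$.

Let $S=\{i:|x_i|\ge T\}$, where $n/k\le T\le B_k$, and suppose its volume $s$ is less than $c_1n$. Note that $s\ge k/4$. Assume first that $S$ satisfies the first alternative of Lemma \ref{L.Witness}. At most $Cs^2/n$ rows of $X$ have $\ell^1$-norm above $(n/s)^2$. The inequality $|(Xx)_i|>\frac12\min\{1,|z|\}T$ holds for no row outside $U$ in case (A), and for at most $Ck^3/n^2$ rows in case (B). If $c_1$ is small, at least half of the witnesses outside $U$ are of neither kind.

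For each such witness $i$, row $i$ yields a node $j\notin S$ with $X_{ij}\ne0$ and $|x_j|\ge T(k/n)^2/C$. Assign to $i$ an edge from $i$ to $j$, or any edge into $i$ if $j=i$. Each edge is assigned at most twice. Hence dividing $T$ by $C(n/k)^2$ multiplies the volume by at least $1+c/(4\log(4n/k))$.

The second alternative can occur only in case (A). The submatrix $qX_{SS}$ then has Gaussian integer entries of size $O(n)$. It is invertible, since no power of $z$ is real. Cramer's rule gives $\|X_{SS}^{-1}\|\le\exp(C\log^2n)$. Using the rows in $S$, we find $j\notin S$ with $|x_j|\ge T\exp(-C\log^2n)$, provided $T\ge\sqrt{B_1}$. There are at most $\log n$ steps of this kind.

Starting from $T=B_k$, we reach volume $c_1n$ after $O(\log^2(n/k))$ steps, and $T$ is divided in total by $\exp(O(\log^3(n/k)))$. In particular $T$ stays above $\sqrt{B_k}\ge n/k$, as required. Reversing the edges gives the last assertion, because $E_0$ contains a positive fraction of the edges.
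\end{proof}

We now bound the singular values. Choose $e,f\in E_0$ uniformly and independently, exchange their heads, and let $X'$ be the resulting matrix. The pair $(X,X')$ is exchangeable, and the two matrices differ in at most two rows. Moreover,
\begin{equation}\label{eq:switch}
X'=X-uv^T,\qquad u=\mathbf 1_{t(e)}-\mathbf 1_{t(f)},\quad v=\mathbf 1_{h(e)}-\mathbf 1_{h(f)},
\end{equation}
where $\mathbf 1_i$ is a coordinate vector. In the erased model \eqref{eq:switch} holds w.h.p., since w.h.p.\ none of the four edges involved is a self-loop or a parallel edge.

\begin{lemma}\label{L.Least}
W.h.p.\ $X$ is invertible and $\|X^{-1}\|\le B_1^8$.
\end{lemma}

\begin{proof}
Write $B=B_1$. When $X$ is invertible, let $Y=X^{-1}$, $g=\max|Y_{ij}|\ge1/B$, and
\[ R(e,f)=1-v^TYu=\det(X-uv^T)/\det X. \]
We first show that
\begin{equation}\label{eq:R}
\PP(X\text{ is invertible and }|R(e,f)|\le gB^{-3})\to0 .
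\end{equation}
Let $e_1,e_2$ be independent copies of $e$. By the Cauchy--Schwarz inequality, the square of this probability is at most the probability that $X$ is invertible and $|R(e_1,f)-R(e_2,f)|\le2gB^{-3}$. We have
\[ R(e_1,f)-R(e_2,f)=x_{h(f)}+y_{t(f)}-c, \]
where $x=Y(\mathbf 1_{t(e_1)}-\mathbf 1_{t(e_2)})$, $y=Y^T(\mathbf 1_{h(e_1)}-\mathbf 1_{h(e_2)})$, and $c$ does not depend on $f$.

Outside an event of probability $o(1)$, we have $\|x\|_\infty\ge gB^{-2}$. Indeed, if $g<B$, then $t(e_1)\ne t(e_2)$ implies $\|x\|_\infty\ge1/(Cn)$. If $g\ge B$, take a row $j$ of $Y$ with an entry of modulus $g$. Multiplied by $B/g$, it satisfies (A) for $X^T$ with $U=\emptyset$. So w.h.p.\ $|x_j|=|Y_{j,t(e_1)}-Y_{j,t(e_2)}|\ge g/B$.

Now apply Lemma \ref{L.Spread} to $B^3x/g$ and $B^3y/g$, with $U=\{t(e_1),t(e_2)\}$, a set which is independent of the pairing. This proves \eqref{eq:R}.

If $X$ is singular, apply Lemma \ref{L.Spread} to large multiples of a right null vector $x$ and a left null vector $y$. Outside an event of probability $o(1)$ we get $v^Tx\ne0$ and $u^Ty\ne0$, so the switch increases the rank. Together with \eqref{eq:R}, this shows that the switch decreases the rank with probability $o(1)$. By exchangeability it also increases the rank with probability $o(1)$. So $X$ is invertible w.h.p.

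Finally, \eqref{eq:R} gives $|\det X'/\det X|\ge gB^{-3}\ge B^{-4}$ w.h.p. By exchangeability this ratio is also at most $B^4$ w.h.p. Hence $g\le B^7$ and $\|Y\|\le ng\le B^8$.
\end{proof}

\begin{lemma}\label{L.Wegner}
There is $\epsilon_0>0$ such that w.h.p., for all $n^{2/3}\le k\le\epsilon_0n$, fewer than $2k$ singular values of $X$ are at most $B_k^{-5}$.
\end{lemma}

\begin{proof}
First fix a sequence $\sqrt n\le k=o(n)$. Put $B=B_k$ and $\eta=B^{-5}$, and let $\mathcal N_k$ count the singular values in $[0,\eta]$. Suppose that $\mathcal N_k\ge k$ and that the conclusion of Lemma \ref{L.Spread} holds. Let $K$ be the span of the right singular vectors of the $k$ smallest singular values, and let $\Pi$ be the orthogonal projection on $K$.

We claim that $\|\Pi v\|\ge B^{-2}$ for all but a fraction $o(1)$ of the pairs $(e,f)$. Suppose this fails for a fixed fraction $\delta$. Let $g$ be a standard complex Gaussian vector in $K$. Its coordinates have variances at most one, with sum $k$, so at least $k/2$ of them have variance at least $k/(2n)$. By Markov's inequality, the following hold together with positive probability: $\|g\|^2\le4k$; $|g_i|\ge k/n$ for at least $k/4$ indices; and $|v^Tg|\le B^{-3/2}$ for a fraction $\delta/2$ of the pairs. Then $x=B^{3/2}g$ satisfies (B) and contradicts Lemma \ref{L.Spread}. The same claim holds for $u$ and the left singular vectors.

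The matrix determinant lemma, applied to $\left(\begin{smallmatrix}\eta&X\\-X^*&\eta\end{smallmatrix}\right)$ and the perturbation \eqref{eq:switch}, gives
\[ \frac{\det(X'^*X'+\eta^2)}{\det(X^*X+\eta^2)}=|1-v^TX^*(XX^*+\eta^2)^{-1}u|^2+\eta^2\,v^T(X^*X+\eta^2)^{-1}v\cdot u^T(XX^*+\eta^2)^{-1}u . \]
By the claim, for almost all pairs the last term is at least $B^{-8}/(4\eta^2)>1$. By exchangeability the ratio exceeds one with probability at most $1/2$. So $\PP(\mathcal N_k\ge k)\le1/2+o(1)$.

The sequence $k$ was arbitrary. Hence there is $\epsilon_0$ with $\PP(\mathcal N_k\ge k)\le2/3$ for all large $n$ and all $\sqrt n\le k\le\epsilon_0n$. A transposition of the pairing changes $\mathcal N_k$ by at most two, so Azuma's inequality gives $\PP(|\mathcal N_k-E\mathcal N_k|\ge t)\le2e^{-t^2/(Cn)}$. Thus $E\mathcal N_k\le k+C\sqrt n$, and a union bound over $k\ge n^{2/3}$ completes the proof.
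\end{proof}

We use the following compactness theorem \cite[Theorem 4.1.9]{Hor}. Suppose subharmonic functions $u_n$ on a domain are locally uniformly bounded above and do not tend to $-\infty$ locally uniformly. Then a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $u$, and along this subsequence
\begin{equation}\label{eq:Hartogs}
\limsup_n\,\sup_Ku_n\le\sup_Ku\qquad\text{for every compact }K .
\end{equation}

\begin{proof}[Proof of the convergence in Theorem \ref{T.Bulk} and of Proposition \ref{P.Formula}]
We begin with uniqueness in \eqref{eq:RDE}, using monotonicity as in \cite{BLS}. Order pairs of laws by requiring $a$ to be stochastically larger and $b$ stochastically smaller. The right sides of \eqref{eq:RDE} preserve this order and take values in $[0,1/\eta]$. Iterating from $(1/\eta,0)$ and from $(0,1/\eta)$ yields a largest and a smallest solution. For any solution, size-biasing gives
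\[ E\frac{(S^+-\eta)S^-}{r^2+S^+S^-}=E[\gamma']\,E\frac{ab}{1+ab}=E\frac{S^+(S^--\eta)}{r^2+S^+S^-}, \]
with $a,b$ independent. So $E[(S^+-S^-)/(r^2+S^+S^-)]=0$. This expectation is strictly increasing in our order, so the two extreme solutions coincide. Write $\psi_\eta(r)=E[r^2/(r^2+S^+S^-)]$. By uniqueness it is continuous in $r$.

For $z\in\C$ put $r=|z|$ and
\[ u_{n,\eta}(z)=\frac1{2n}\log\det\big((M-z)^*(M-z)+\eta^2\big),\qquad u_n(z)=\frac1n\log|\det(M-z)| . \]
These functions are subharmonic, by the Cauchy--Binet formula, and $u_{n,\eta}$ is $1/\eta$-Lipschitz.

Delete, for the moment, all edges at nodes with a degree above $\Delta$. The matrix then has bounded norm. The configuration model converges locally in probability to the Galton--Watson tree in which the type of a node reached along, or against, an edge is size-biased by its in-degree, or out-degree, respectively. On a tree the phase of $z$ can be removed by diagonal unitary matrices. So, by the method of moments, the singular value distribution of $M-z$ converges in probability to a law depending only on $r$.

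Entries of the inverse of $\left(\begin{smallmatrix}\eta&M-z\\-(M-z)^*&\eta\end{smallmatrix}\right)$ converge locally too, by polynomial approximation. On the tree, the Schur complement onto the two coordinates of a node is $\left(\begin{smallmatrix}S^+&-z\\\bar z&S^-\end{smallmatrix}\right)$. Here each outbound edge contributes $w'^2a_j$ to $S^+$ and each inbound edge contributes $b_j$ to $S^-$. Inverting the same $2\times2$ matrix on a subtree gives \eqref{eq:RDE}, with zero contributions from deleted edges. It also shows that $r\partial_ru_{n,\eta}$ converges to $E[r^2/(r^2+S^+S^-)]$.

The deletion has rank at most $\epsilon_\Delta n$, where $\epsilon_\Delta\to0$ as $\Delta\to\infty$, and erasure has rank $o(n)$. The sum of the singular values of $M-z$ is $O(n)$. Letting $\Delta\to\infty$, we conclude that the singular value distribution of the full matrix $M-z$ converges in probability to a law $\mathcal S_r$, and that
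\[ u_{n,\eta}(z)\toP\Phi_\eta(r):=\tfrac12\int\log(s^2+\eta^2)\,d\mathcal S_r(s). \]
Any limit of solutions of the truncated equations solves \eqref{eq:RDE}. Passing to the limit in the integrated form of the derivative gives $r\Phi_\eta'(r)=\psi_\eta(r)$. Let $\Phi=\lim_{\eta\downarrow0}\Phi_\eta$.

Let $z\in\mathcal Z$. Since $(M-z)^{-1}=X^{-1}\Omega$, the product of its $J$ largest singular values is at most the corresponding product for $X^{-1}$ times that for $\Omega$. By Lemmas \ref{L.Least} and \ref{L.Wegner}, for small $\epsilon$, w.h.p.\ for all $J\le\epsilon n$ the logarithm of this product is at most
\[ Cn^{2/3}\log^4n+C\sum_{j\le\epsilon n}\log^4(3n/j)+\epsilon n\log(C/\epsilon). \]
Divided by $n$, this tends to zero as $n\to\infty$ and then $\epsilon\to0$. So the logarithm is uniformly integrable in probability, and $u_n(z)\toP\Phi(|z|)>-\infty$.

Pass to a subsequence along which these limits hold a.s.\ for all $z\in\mathcal Z$ and all rational $\eta$. Then $u_{n,\eta}\to\Phi_\eta(|\cdot|)$ locally uniformly. Hence $\Phi_\eta(|\cdot|)$ and $\Phi(|\cdot|)$ are subharmonic, so $\Phi_\eta$ and $\Phi$ are convex in $\log r$ and continuous for $r>0$. The compactness theorem applies to $u_n$. Any subharmonic limit $u$ satisfies $u\le\Phi(|\cdot|)$, because $u_n\le u_{n,\eta}$. By \eqref{eq:Hartogs}, $u\ge\Phi(|\cdot|)$ on the dense set $\mathcal Z$. Upper semicontinuity of $u$ gives $u=\Phi(|\cdot|)$.

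Taking Laplacians, $\Lambda_n$ converges vaguely. It is tight, since $\sum_j|\lambda_j|\le\sum_{i,j}|M_{ij}|=O(n)$. At points of continuity, the limit gives the disc of radius $r$ the mass $r\Phi'(r)$, which equals $\lim_\eta\psi_\eta(r)$ by convexity. Restoring the nodes outside the core gives the stated formula.
\end{proof}

\begin{proof}[Proof that the radius in Theorem \ref{T.Bulk} is $\rho$]
Let $r>\rho$, and choose $\theta\in(0,2]$ with $\varphi(\theta)<r^\theta$. In \eqref{eq:RDE}, bound the denominators below by $r^2$. Subadditivity of $x^{\theta/2}$ gives
\[ r^\theta E[a^{\theta/2}]\le\eta^{\theta/2}+\varphi(\theta)E[a^{\theta/2}], \]
and the same holds for $b$. So $a,b\to0$ in probability as $\eta\to0$. By Proposition \ref{P.Formula}, $\Lambda(|\lambda|>\rho)=0$.

Now suppose that the radius is less than some $r<\rho$. Then $S^+S^-\to0$ in probability as $\eta\to0$. Hence $a(\eta+b)\to0$ in probability, for independent $a$ and $b$. For each $\delta$, the upper $\delta$-quantiles $q_1$ of $a$ and $q_2$ of $\eta+b$ therefore satisfy $q_1q_2\to0$. Let $\delta\to0$ slowly and put $t=\sqrt{q_2/q_1}$. Then $\tilde a=ta$ and $(\eta+b)/t$ both tend to zero in probability. By \eqref{eq:RDE}, $\tilde a$ stochastically dominates
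\begin{equation}\label{eq:lower}
\Big(\zeta+\frac{r^2}{w'^2\sum_{j\le\xi'}\tilde a_j}\Big)^{-1},\qquad\text{where }\zeta=S^-_{\gamma'-1}/t\to0\text{ in probability}.
\end{equation}

Iterate \eqref{eq:lower} for $m$ generations of the outbound Galton--Watson tree. For a node $v$ in generation $m$, let $W_v$ be the product of $(w'/r)^2$ over its strict ancestors, and put $Y=\sum_vW_v\tilde a_v$. Condition on the tree and its types. If all the variables $\zeta$ are small enough, the iterated expression is at least $Y/2$ whenever $Y\le1$. By monotonicity it is then always at least $\frac12\min\{Y,1\}$. The $\tilde a_v$ are i.i.d.\ and independent of the $\zeta$'s, and
\[ \min\{Y,1\}\ge1-\prod_v\big(1-\min\{W_v,1\}\min\{\tilde a_v,1\}\big). \]
Take expectations and divide by $E\min\{\tilde a,1\}$, which is positive and tends to zero. Fatou's lemma gives, for every $m$,
\begin{equation}\label{eq:two}
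2\ge E\sum_v\min\{W_v,1\}=\int\min\Big\{1,\prod_{j\le m}(x_j/r)^2\Big\}\,d\chi^{\otimes m}(x),
\end{equation}
where $\chi(\cdot)=E[\gamma'\xi'1(w'\in\cdot)]/E[\gamma']$.

Since $r<\rho$ and $\nu>1$, the function $k(\theta)=\int(x/r)^\theta d\chi=\varphi(\theta)r^{-\theta}$ exceeds one on $[0,2]$. By compactness this remains true after restricting $\chi$ to a suitable finite set, which we do. Let $\theta$ minimize $k$ on $[0,2]$. Tilt $\chi$ by $(x/r)^\theta/k(\theta)$ and let $T=\sum_{j\le m}\log(x_j/r)$. The integral in \eqref{eq:two} is at least
\[ k(\theta)^m\,E[e^{-\theta T}\min\{1,e^{2T}\}]. \]
The drift of $T$ is zero if $0<\theta<2$, nonnegative if $\theta=0$, and nonpositive if $\theta=2$. In each case the law of large numbers shows that the last expectation is $e^{-o(m)}$. This contradicts \eqref{eq:two} for large $m$.
\end{proof}

\subsection{The largest eigenvalues}

We return to the whole multigraph and assume Condition \ref{C}. Write
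\[ f_n(z)=\det(I-zM)=\sum_k(-z)^kc_k,\qquad c_k=\sum_{|S|=k}\det(A_{SS})\prod_{i\in S}w_i . \]
The nonzero eigenvalues of $M$ are the reciprocals of the zeros of $f_n$.

\begin{lemma}\label{L.Moment}
Let $0<\theta\le2$ and $\bar\varphi>\varphi(\theta)$. For all large $n$ and all $k$,
\[ E|c_k|^\theta\le C\bar\varphi^{\,k}\big(1+1(\theta>1)\,Q_n(\theta)\big). \]
\end{lemma}

\begin{proof}
We may assume $1\le k\le L$. Put
\[ p_S=\prod_{i\in S}N_iD_i,\qquad m_S=p_S\Big/\binom Lk,\qquad \nu_n=\frac1L\sum_iN_iD_i . \]
Write $N(S)$ and $D(S)$ for the total degrees of $S$. We study $Z(a)=\sum_{|S|=k}a_S\det A_{SS}$ for arbitrary complex coefficients $a_S$. The permanent of $A_{SS}$ has mean $m_S$, and $\det A_{SS}$ is an integer. Therefore
\begin{equation}\label{eq:L1}
E|Z(a)|^\theta\le\sum_S|a_S|^\theta m_S\qquad(0<\theta\le1).
\end{equation}

For the second moment, let $\mathbf d_i,\mathbf n_i\in\mathbb R^L$ be the indicator vectors of the outbound and inbound stubs of node $i$, and let $\mathbf d_S,\mathbf n_S$ be their wedge products over $S$. If $\Pi$ is the permutation matrix of the pairing, then $\det A_{SS}=\mathbf d_S^T(\wedge^k\Pi)\mathbf n_S$. Thus $Z(a)=\mathrm{tr}(T^T\wedge^k\Pi)$, where
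\[ T=\sum_Sa_S\mathbf d_S\mathbf n_S^T,\qquad\|T\|_{\rm HS}^2=\sum_S|a_S|^2p_S . \]
Let $\mathbf u$ be the constant unit vector. Then $\wedge^k\C^L$ is the orthogonal sum of $\wedge^k\mathbf u^\perp$ and $\mathbf u\wedge(\wedge^{k-1}\mathbf u^\perp)$. These are inequivalent irreducible representations of the symmetric group \cite[Proposition 3.12 and Exercise 4.6]{FH}. If $T_0,T_1$ are the compressions of $T$ to them, Schur orthogonality gives
\[ E|Z(a)|^2=\frac{\|T_0\|_{\rm HS}^2}{\binom{L-1}k}+\frac{\|T_1\|_{\rm HS}^2}{\binom{L-1}{k-1}}\le\binom Lk^{-1}\Big((k+1)\|T\|_{\rm HS}^2+\frac Lk\|T_1\|_{\rm HS}^2\Big), \]
where the term with $T_0$ is absent if $k=L$.

Contraction with $\mathbf u$ vanishes on the first summand and is an isometry on the second. So $T_1$ has the same norm as
\[ \frac1L\sum_Sa_S\sum_{i,j\in S}\pm D_iN_j\,\mathbf d_{S\setminus i}\,\mathbf n_{S\setminus j}^T . \]
The terms with $i\ne j$ are orthogonal to each other and to the rest. They contribute at most $L^{-2}\sum_S|a_S|^2p_SD(S)N(S)$ to the squared norm. By the Cauchy--Schwarz inequality, the terms with $i=j$ contribute
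\[ L^{-2}\sum_{|R|=k-1}p_R\Big|\sum_{i\notin R}a_{R\cup i}N_iD_i\Big|^2\le\frac{k\nu_n}L\sum_S|a_S|^2p_S . \]
Hence $E|Z(a)|^2\le\sum_S|a_S|^2m_Sh_S$, where $h_S=k+1+\nu_n+D(S)N(S)/L$.

View $Z$ as a linear function of $(a_Sh_S)_S$, on the measure space that gives $S$ the mass $m_S/h_S$. By \eqref{eq:L1} and the last bound, it is a contraction on both $L^1$ and $L^2$. The Riesz--Thorin theorem yields
\begin{equation}\label{eq:interp}
E|Z(a)|^\theta\le\sum_S|a_S|^\theta m_Sh_S^{\theta-1}\qquad(1\le\theta\le2).
\end{equation}

Now take $a_S=\prod_{i\in S}w_i$. Put $g_i=N_iD_iw_i^\theta$ and $\varphi_n=\sum_ig_i/L$, so that $\varphi_n\to\varphi(\theta)$. At most $L$ of the $g_i$ are nonzero, so Maclaurin's inequality gives $\sum_{|S|=k}\prod_{i\in S}g_i\le\binom Lk\varphi_n^k$. With \eqref{eq:L1}, this settles the case $\theta\le1$.

For $\theta>1$, use $h_S^{\theta-1}\le Ck+\sum_{i\ne j\in S}(D_iN_j/L)^{\theta-1}$ in \eqref{eq:interp}. In the second term, sum over $S\setminus\{i,j\}$ by Maclaurin's inequality, and use $\binom L{k-2}/\binom Lk\le k^4/L^2$. We obtain
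\[ E|c_k|^\theta\le Ck\varphi_n^k+k^4\varphi_n^{k-2}Q_n(\theta).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorems \ref{T.P} and \ref{T.A}]
For $M=P$ and $\theta\ge1$, the two sums in \eqref{eq:Q} are at most $L$ and $L^\theta$, so $Q_n(\theta)\le1$. Let $\theta\in(0,2]$ be arbitrary if $M=P$, and as in Theorem \ref{T.A} if $M=A$. Fix $R$ with $\varphi(\theta)R^\theta<1$. By Lemma \ref{L.Moment}, $\sum_k|c_k|R^k$ is tight. So $f_n$ is tight as a random holomorphic function on $\{|z|<R\}$.

We next identify the limit. The expected number of directed cycles of length $\ell$ through a node with a degree above $\Delta$ is at most
\[ (1+o(1))\,\nu_n^{\ell-1}L^{-1}\sum_iN_iD_i\,1(\max\{N_i,D_i\}>\Delta), \]
which is small for large $\Delta$, by Condition \ref{C}(c). Among the remaining nodes, the expected number of intersecting pairs of cycles of bounded length is $O(1/n)$. Any $j$ compatible pairs of stubs occur with probability $(1+o(1))L^{-j}$. Hence the joint factorial moments of the cycle counts, classified by length and degrees, converge to those of independent Poisson variables.

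It follows that the cycles of bounded length are w.h.p.\ disjoint. With the weights $W=\prod w_i$, they converge to the Poisson collection of Subsection \ref{SS.P}, where $W=1$ if $M=A$. Expanding the determinant over disjoint cycles, the coefficients of $f_n$ converge jointly to those of the formal series
\[ \Psi(z)=\prod_{\rm cycles}(1-Wz^\ell). \]
Therefore $f_n\Rightarrow\Psi$ on $\{|z|<R\}$.

It remains to find the zeros of $\Psi$. We have
\begin{equation}\label{eq:sum}
E\sum_{\rm cycles}(WR^\ell)^\theta=\sum_\ell(\varphi(\theta)R^\theta)^\ell/\ell<\infty .
\end{equation}
In particular, only finitely many cycles have $W^{1/\ell}\ge1/R$. If $\theta\le1$, the product converges absolutely, and its zeros are those of its factors.

If $\theta>1$, let $Y_\ell$ be the total weight of the cycles of length $\ell$ minus its mean $\varphi(1)^\ell/\ell$. The von Bahr--Esseen inequality, applied to this compensated Poisson sum, gives $E|Y_\ell|^\theta\le2\varphi(\theta)^\ell/\ell$. As formal series,
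\[ \Psi(z)=(1-\varphi(1)z)\,\exp\Big(-\sum_\ell Y_\ell z^\ell\Big)\prod_{\rm cycles}(1-Wz^\ell)e^{Wz^\ell}. \]
The sum converges a.s.\ on $\{|z|<R\}$. The product converges absolutely there, by \eqref{eq:sum} and $\theta\le2$. So the zeros of $\Psi$ in this disc are those of the factors $1-Wz^\ell$ and $1-\varphi(1)z$.

By Hurwitz's theorem the zeros of $f_n$ converge to those of $\Psi$. For $M=A$ we have $R<1$, so $1/\nu$ is the only possible zero. Letting $R\uparrow\nu^{-1/\theta}$ gives $\lambda_1\toP\nu$ and the upper bound in Theorem \ref{T.A}.

For $M=P$ let $R\uparrow1/\rho$. If $\rho=\inf_{\theta\le1}\varphi(\theta)^{1/\theta}$, we can always take $\theta\le1$. Otherwise we take $\theta>1$, and $\varphi(1)>\rho$. In both cases we obtain the point process $\Xi$. If $\xi\ge1$, then $\varphi(\theta)\ge\varphi(1)=1>\varphi(2)$ for $\theta\le1$, so $1\in\Xi$.

Finally, Theorem \ref{T.Bulk} gives $|\lambda_j|\ge\rho-\epsilon$ w.h.p.\ for each fixed $j$. This completes both proofs.
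\end{proof}

\begin{proof}[Proof of Theorem \ref{T.Power}]
\emph{The upper bound.} Let $1<\alpha'<\alpha$ and $1<\beta'<\beta$. Conditioning on $\{\xi_i\}$ and using $E[\xi^{\beta'}]<\infty$, we get
\[ \sum_iN_iD_i^\theta\le\sum_i(\gamma_i+1)(\xi_i+1)^\theta=O_\PP(n^{\max\{1,\theta/\beta'\}}), \]
and similarly for the other sum in \eqref{eq:Q}. So $Q_n(\theta)\toP0$ whenever $1<\theta\le2$ and $\theta\sigma<1$. Theorem \ref{T.A} gives the limit of $\lambda_1$ and the upper bound on $|\lambda_j|$. It also gives the lower bound when $\sigma\le1/2$.

From now on let $\sigma>1/2$, so that $\alpha,\beta<2$. Fix $0<\epsilon<1/30$ with $\sigma-9\epsilon>1/2$, and put $R=\mu^{-(\sigma-8\epsilon)}$. The main step is to prove that
\begin{equation}\label{eq:large}
\max_{|z|=R}|f_n(z)|>n^\epsilon\qquad\text{w.h.p.}
\end{equation}

\emph{Hubs.} Let
\[ I=\{i:\gamma_i>n^{1/\alpha-\epsilon},\ \xi_i\ge1\},\qquad O=\{i:\xi_i>n^{1/\beta-\epsilon},\ \gamma_i\ge1\}. \]
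By independence and regular variation, the following hold w.h.p. The sets $I$ and $O$ are disjoint and have sizes $n^{\alpha\epsilon+o(1)}$ and $n^{\beta\epsilon+o(1)}$. The maximal in- and out-degrees are $n^{1/\alpha+o(1)}$ and $n^{1/\beta+o(1)}$. The empirical laws of $N_b/n^{1/\alpha-\epsilon}$, $b\in I$, and of $D_a/n^{1/\beta-\epsilon}$, $a\in O$, converge to Pareto laws, which are continuous. We condition on such degrees. The entries of $A$ are hypergeometric, so Chernoff's bound gives, w.h.p.,
\begin{equation}\label{eq:mult}
|A_{ab}-D_aN_b/L|\le n^{\sigma/2+\epsilon}\qquad\text{for all }a\in O,\ b\in I.
\end{equation}

Let $\mathcal X$ consist of one outbound stub from each node of $I$, and $\mathcal Y$ of one inbound stub from each node of $O$. Let $k$ be the least length of a walk that starts with a stub of $\mathcal X$ and ends with a stub of $\mathcal Y$. Let $m_{xy}$ count the walks of length $k$ from $x\in\mathcal X$ to $y\in\mathcal Y$. We claim that w.h.p.
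\begin{equation}\label{eq:dist}
k\le\big(1-(\alpha+\beta)\epsilon+\epsilon/2\big)\log_\mu n,\qquad1\le\sum_{x,y}m_{xy}\le n^\epsilon .
\end{equation}

To see this, fix a small $\delta>0$ and choose $\Delta$ with $E[\gamma\xi1(\gamma,\xi\le\Delta)]/\mu>\mu^{1-\delta}$. Explore forward from $\mathcal X$, generation by generation, continuing only through new nodes with both degrees at most $\Delta$. As long as $o(n)$ stubs have been used, each pairing yields at most $\Delta$ new outbound stubs, with conditional mean exceeding $\mu^{1-\delta}$ by a constant. The first generation has polynomial size. By Azuma's inequality, w.h.p.\ each generation is at least $\mu^{1-\delta}$ times the previous one, until one exceeds $n^{1-\beta\epsilon+\delta}=o(n)$. Pairing that generation hits $\mathcal Y$ w.h.p., unless $\mathcal Y$ was hit before. For small $\delta$ this proves the bound on $k$.

A shortest walk repeats no edge. The expected number of walks from $\mathcal X$ to $\mathcal Y$ with $j=O(\log n)$ distinct edges is at most $(1+o(1))|\mathcal X||\mathcal Y|\nu_n^{j-1}/L$. Summed up to the bound on $k$, this is at most $n^{\epsilon/2+o(1)}$. Markov's inequality completes the proof of \eqref{eq:dist}.

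\emph{Four copies of the graph.} Take two uniform permutations of $\mathcal X$, indexed by $i=1,2$, and two of $\mathcal Y$, indexed by $j=1,2$, all independent. Relabeling the stubs by them gives four pairings, each of them uniform. Denote their adjacency matrices by $A^{ij}$, and put $f^{ij}(z)=\det(I-zA^{ij})$. Let $b_i(x)\in I$ and $a_j(y)\in O$ be the nodes carrying the relabeled stubs. Two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:box}
\PP\Big(\max_{|z|=R}|f_n|\le n^\epsilon\Big)^4\le\PP\Big(\max_{|z|=R}|f^{ij}|\le n^\epsilon\text{ for all }i,j\Big).
\end{equation}

In $\sum_{i,j}(-1)^{i+j}\mathrm{tr}\,(A^{ij})^\ell$, the closed walks that avoid $\mathcal X$ or avoid $\mathcal Y$ cancel. A shortest walk from $\mathcal X$ to $\mathcal Y$ uses no other stub of $\mathcal X\cup\mathcal Y$, so these walks are the same in all four graphs, up to relabeling their ends. A closed walk using both sets has length at least $k+1$. If its length is $k+1$, it consists of a shortest walk followed by one edge from $O$ to $I$, and such edges are unaffected by the relabeling. Since $\log f^{ij}=-\sum_\ell z^\ell\,\mathrm{tr}\,(A^{ij})^\ell/\ell$, we obtain
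\[ f^{11}f^{22}-f^{12}f^{21}=-Tz^{k+1}+O(z^{k+2}),\qquad T=\sum_{x,y}m_{xy}\sum_{i,j}(-1)^{i+j}A_{a_j(y),\,b_i(x)} . \]
By \eqref{eq:mult} and \eqref{eq:dist},
\[ T=\frac1L\sum_x\big(N_{b_1(x)}-N_{b_2(x)}\big)C_x+O(n^{\sigma/2+2\epsilon}),\qquad C_x=\sum_ym_{xy}\big(D_{a_1(y)}-D_{a_2(y)}\big). \]

Fix $x_0,y_0$ with $m_{x_0y_0}\ge1$. Reveal all the values $a_j(y)$ and $b_i(x)$ that matter in these sums, except $a_1(y_0)$ and $b_1(x_0)$. There are $O(n^\epsilon)$ of them. So $a_1(y_0)$ is still uniform on all but a vanishing fraction of $O$, and likewise for $b_1(x_0)$ and $I$. Because the Pareto laws are continuous, revealing $a_1(y_0)$ gives $|C_{x_0}|\ge n^{1/\beta-2\epsilon}$ w.h.p. Revealing $b_1(x_0)$ then shows that the sum over $x$ has modulus at least $n^{1/\alpha+1/\beta-4\epsilon}$ w.h.p. Hence $|T|\ge n^{\sigma-5\epsilon}$ w.h.p.

Since $k+1\le\log_\mu n$, Cauchy's estimate gives
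\[ \max_{|z|=R}|f^{11}f^{22}-f^{12}f^{21}|\ge|T|R^{k+1}\ge n^{3\epsilon}\qquad\text{w.h.p.} \]
So the right side of \eqref{eq:box} tends to zero, which proves \eqref{eq:large}.

\emph{From large values to zeros.} Put $R'=\mu^{-(\sigma-9\epsilon)}$ and fix $R''$ with $R<R'<R''<\mu^{-1/2}$. Lemma \ref{L.Moment} with $\theta=2$, together with $Q_n(2)\le\nu_n^2L$, gives $|f_n|\le n$ on $\{|z|\le R''\}$ w.h.p. By Jensen's formula, $f_n$ has $O(\log n)$ zeros in any smaller disc. As $R''$ can be arbitrarily close to $\mu^{-1/2}$, this proves the upper bound on the number of outliers. Lemma \ref{L.Moment} with $\theta=1$ gives $|f_n|\le\log n$ on $\{|z|\le1/(2\mu)\}$ w.h.p.

Consider any deterministic sequence of polynomials with $f_n(0)=1$ that satisfies these two bounds and \eqref{eq:large}. Suppose that along a subsequence $f_n$ has $o(\log n)$ zeros in $\{|z|<R'\}$. A subsequential limit $u$ of the subharmonic functions $\log|f_n|/\log n$ is then harmonic in this disc. It satisfies $u\le0$ near the origin, and $u(0)\ge0$ by \eqref{eq:Hartogs}. So $u=0$ in the disc, and \eqref{eq:Hartogs} contradicts \eqref{eq:large}.

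Hence there is $c>0$ such that w.h.p.\ at least $c\log n$ eigenvalues have modulus greater than $1/R'=\mu^{\sigma-9\epsilon}$. As $\epsilon$ can be arbitrarily small, the theorem follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BS} \'A. Backhausz and B. Szegedy. On the almost eigenvectors of random regular graphs. \emph{Ann. Probab.} 47 (2019).
\bibitem{BC} C. Bordenave and D. Chafa\"{\i}. Around the circular law. \emph{Probab. Surv.} 9 (2012).
\bibitem{BCG} C. Bordenave, D. Chafa\"{\i} and D. Garc\'{\i}a-Zelada. Convergence of the spectral radius of a random matrix through its characteristic polynomial. \emph{Probab. Theory Related Fields} 182 (2022).
\bibitem{BLS} C. Bordenave, M. Lelarge and J. Salez. Matchings on infinite graphs. \emph{Probab. Theory Related Fields} 157 (2013).
\bibitem{BZ} C. Bordenave and Y. Zhu. A second eigenvalue lower bound for the directed configuration model. arXiv:2611.07104.
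\bibitem{CO} N. Chen and M. Olvera-Cravioto. Directed random graphs with given degree distributions. \emph{Stoch. Syst.} 3 (2013). Numbering refers to the arXiv version of July 2012.
\bibitem{Coste} S. Coste. The spectral gap of sparse random digraphs. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57 (2021).
\bibitem{Coste2} S. Coste. Sparse matrices: convergence of the characteristic polynomial seen from infinity. \emph{Electron. J. Probab.} 28 (2023).
\bibitem{CLZ} S. Coste, G. Lambert and Y. Zhu. The characteristic polynomial of sums of random permutations and regular digraphs. \emph{Int. Math. Res. Not.} (2024).
\bibitem{CZ} S. Coste and Y. Zhu. The spectral edge of sparse directed Erd\H{o}s--R\'enyi graphs. arXiv:2609.18369.
\bibitem{CTV} K. Costello, T. Tao and V. Vu. Random symmetric matrices are almost surely nonsingular. \emph{Duke Math. J.} 135 (2006).
\bibitem{DES} B. Derrida, M. R. Evans and E. R. Speer. Mean field theory of directed polymers with random complex weights. \emph{Comm. Math. Phys.} 156 (1993).
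\bibitem{FH} W. Fulton and J. Harris. \emph{Representation Theory: A First Course}. Springer, 1991.
\bibitem{HPS} C. Hall, D. Puder and W. Sawin. Ramanujan coverings of graphs. \emph{Adv. Math.} 323 (2018).
\bibitem{HH} Y. He and J. Huang. The oriented Kesten--McKay law for random regular digraphs. arXiv:2609.05297.
\bibitem{Hor} L. H\"ormander. \emph{The Analysis of Linear Partial Differential Operators I}. Springer, 1983.
\bibitem{Huang} J. Huang. Invertibility of adjacency matrices for random $d$-regular graphs. \emph{Duke Math. J.} 170 (2021).
\bibitem{JL} S. Janson and M. Luczak. A simple solution to the $k$-core problem. \emph{Random Structures Algorithms} 30 (2007).
\bibitem{MNR} F. L. Metz, I. Neri and T. Rogers. Spectral theory of sparse non-Hermitian random matrices. \emph{J. Phys. A} 52 (2019).
\bibitem{NM} I. Neri and F. L. Metz. Linear stability analysis for large dynamical systems on directed random graphs. arXiv:1908.07092.
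\bibitem{SSS} A. Sah, J. Sahasrabudhe and M. Sawhney. The limiting spectral law for sparse iid matrices. arXiv:2310.17635.
\end{thebibliography}

\end{document}
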